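\documentclass[reqno,centertags,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathfrak D}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Long-time validity of a higher-order model]{Long-time Validity of the
Higher-order Hamiltonian Model for Unidirectional Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Water waves, KdV--BBM equation, long-time approximation, KdV hierarchy, solitons}
\subjclass[2020]{76B15, 35Q53, 37K15}

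\begin{abstract}
The fifth-order Hamiltonian equation of KdV--BBM type due to Bona, Carvajal, Panthee and
Scialom is compared with the full equations for two-dimensional gravity waves. Those authors
hoped for an error of order $\e^3t$ on the time scale $\e^{-2}$, the square of the Boussinesq
scale. This is proved here for an open and dense set of Schwartz profiles, with no restriction
on their size or on the number of solitons they contain. In fact, the error is
$O(\e^2+\e^3t)$ in every Sobolev norm up to the time $\e^{-3+\delta}$, for any $\delta>0$.
A matching lower bound is also established. The main tool is a bound of subpolynomial growth
for the KdV flow linearized about a large, dispersing solution.
\end{abstract}
\maketitle

\section{Introduction}

A long wave of small amplitude in a channel of constant depth can travel a great many times
its own length before it loses its identity. Suppose the liquid is ideal, the flow is
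two-dimensional and irrotational, and gravity is the only restoring force. Let $\e$ be the
ratio of amplitude to depth and also the square of the ratio of depth to wavelength. (Any fixed
Stokes number can be absorbed in the initial data.) In scaled variables, the elevation $\eta$ of
the surface and the trace $\psi$ of the velocity potential upon it satisfy
\begin{equation}\label{euler}
\eta_t=\frac1\e\mathcal G[\e\eta]\psi,\qquad
\psi_t+\eta+\frac\e2\psi_x^2
-\frac{(\mathcal G[\e\eta]\psi+\e^2\eta_x\psi_x)^2}{2(1+\e^3\eta_x^2)}=0,\qquad x\in\R.
\end{equation}
Here $\mathcal G[\e\eta]\psi$ is the value of $\Psi_z-\e^2\eta_x\Psi_x$ at $z=\e\eta$, where
$\e\Psi_{xx}+\Psi_{zz}=0$ for $-1<z<\e\eta$, $\Psi=\psi$ on the surface and $\Psi_z=0$ on the
bottom.

Right-going solutions of \eqref{euler} are described by the KdV or the BBM equation, with an
error $O(\e^2t)$, on the Boussinesq time scale $1/\e$ (see \cite{Cr,SW,BCL,AL,La}). To follow
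waves for longer, Bona, Carvajal, Panthee and Scialom \cite{BCPS} derived a family of
second-order correct equations and recommended its Hamiltonian members,
\begin{equation}\label{model}
\begin{split}
\zeta_t+\zeta_x&+\frac\e{12}(\zeta_{xxx}-\zeta_{xxt})
+\e^2(\delta_1\zeta_{xxxxt}+\delta_2\zeta_{xxxxx})\\
&+\frac34\e(\zeta^2)_x+\frac7{48}\e^2\big((\zeta^2)_{xx}-\zeta_x^2\big)_x
-\frac18\e^2(\zeta^3)_x=0,
\end{split}
\end{equation}
in which $\delta_1>0$ and $\delta_2=\delta_1+\frac7{180}$. They proved that \eqref{model} is
globally well-posed (see also \cite{CP}). The property for which the model was designed was left
open. As formulated in \cite[Section 4]{BCPS}, it is that \eqref{model} should approximate
\eqref{euler} with an error $O(\e^3t)$ for times at least of order $\e^{-2}$.

The present paper proves this for generic localized data, and on the much longer interval
$t\le\e^{-3+\delta}$. That is almost the whole range in which $\e^3t$ is small. The error is
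also shown to be no smaller than a multiple of $\e^3t$.

Higher-order corrections to the KdV description of \eqref{euler} have been justified before on the
Boussinesq time scale, notably by Wright \cite{Wr} and Bambusi \cite{Ba}. The cubic lifespan
bound of Harrop-Griffiths, Ifrim and Tataru \cite{HIT} also corresponds to that scale when
applied to long waves. The obstacle to going further is the factor $e^{C\e t}$ in the usual
stability estimates. It permits only a logarithmic extension, such as Hong and Jang \cite{HJ}
recently obtained for a Boussinesq equation.

The exponential factor is removed here by combining integrability with dispersion. Kodama's
transformation \cite{Ko,HK} turns both \eqref{euler} and \eqref{model} into perturbations of a
flow of the KdV hierarchy; see \cite{Ba,GPR} for closely related reductions. The perturbation
is not integrable, but it is cubic, so its effect on dispersing waves is almost integrable in time.
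To use this one needs the linearized flow about a large dispersing solution to grow more slowly
than any power of time. That is Theorem \ref{linear}. The difficulty is that a generic potential
reflects long waves totally, which is the origin of the collisionless shock of \cite{DVZ}. It is
overcome by using the positivity of the diagonal Green function in place of explicit asymptotics.

Perturbing about large solutions on the line in this way goes back to the work of Deift and Zhou
\cite{DZ} on the defocusing Schr\"odinger equation. Several other borrowed ideas enter:
the squared-eigenfunction expansion of Sachs \cite{Sa}, non-analytic extension of scattering
data \cite{MM}, the diagonal Green function as a basic variable \cite{KV}, removal of solitons by
B\"acklund transformations (compare \cite{MP}), the weighted energies of Kato \cite{Ka} and
Alinhac \cite{Al}, normal forms \cite{Sh} and conformal coordinates \cite{DKSZ,HIT}.

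The plan is as follows. Section \ref{sec2} contains the formal reductions and the main results.
The linearized flow is studied in Section \ref{sec3}. The approximation theorem is proved in
Section \ref{sec4}, subject to a bound on high frequencies that is supplied in Section \ref{sec5}.
The lower bound is derived from the dispersion relation in Section \ref{sec6}, and Section
\ref{sec7} records what remains open.

\section{Reduction of the Equations and the Main Results}\label{sec2}

\subsection{Model Equations}
Put $D=-i\p_x$, and let $\Omega=\Omega(D)$ have the odd symbol with
$\Omega(\xi)^2=\xi\tanh(\sqrt\e\xi)/\sqrt\e$ and $\Omega(\xi)>0$ for $\xi>0$. The following
standard facts are taken from \cite[Chapters 3, 4 and Appendix A]{La}.
\begin{itemize}
\item[(G1)] $\e^{-1}\mathcal G[h]=\Omega\mathcal M(h)\Omega$, where $\mathcal M(0)=I$ and
$\mathcal M$ is a bounded analytic map from a ball about $0$ in $H^{n+3}$ to the operators on
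$H^n$. The radius and the bound are independent of $\e$.
\item[(G2)] The derivative of $\mathcal G[\e\eta]\psi$ with respect to $\eta$ in the direction
$h$ is $-\e\mathcal G(\mathsf wh)-\e^2(\mathsf vh)_x$, where
$\mathsf w=(\mathcal G\psi+\e^2\eta_x\psi_x)/(1+\e^3\eta_x^2)$ and
$\mathsf v=\psi_x-\e\mathsf w\eta_x$.
\item[(G3)] $\e^{-1}\mathcal G[\e\eta]\psi=-\p_x\{h\psi_x+\frac\e3(h^3\psi_{xx})_x
+\frac2{15}\e^2\p_x^5\psi+O(\e^3)\}$ with $h=1+\e\eta$. The expansion continues to every order with
differential polynomials as coefficients. Its remainders are bounded in $H^n$ when
$(\eta,\psi_x)$ is bounded in a sufficiently high Sobolev space.
\item[(G4)] The system \eqref{euler} is locally well-posed for $(\eta,\psi_x)$ in Sobolev
spaces of high order. For small $\e$, a solution continues as long as such a norm stays below a
fixed bound.
\end{itemize}

Substitution in (G3) shows that \eqref{euler} formally preserves, up to $O(\e^3)$, the relation
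$\psi_x=\mathcal V(\eta)$, where
\begin{equation}\label{velocity}
\mathcal V(\eta)=\eta-\e\Big(\frac14\eta^2+\frac16\eta_{xx}\Big)
+\e^2\Big(\frac18\eta^3-\frac9{16}\eta_x^2-\frac14\eta\eta_{xx}-\frac1{40}\eta_{xxxx}\Big).
\end{equation}
This is the second-order one-way {\it ansatz}, written for the surface potential. To the same
order, $\eta$ then satisfies the extended KdV equation (see \cite{MS})
\begin{equation}\label{ekdv}
\eta_t+\p_x\Big\{\eta+\e\Big(\frac34\eta^2+\frac16\eta_{xx}\Big)
+\e^2\Big(\frac5{12}\eta\eta_{xx}+\frac{13}{48}\eta_x^2-\frac18\eta^3
+\frac{19}{360}\eta_{xxxx}\Big)\Big\}=0 .
\end{equation}
Eliminating the mixed derivatives from \eqref{model} gives the same equation.

Two further orders will be needed, though only in outline. From now on, $x$ stands for $x-t$ and
$\tau=\e t/6$. A differential polynomial is graded by giving weight $2$ to the unknowns and
weight $1$ to $\p_x$. The symbol $\mathcal Q(f,g)$ denotes any differential polynomial in the
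unknowns, with bounded coefficients, each of whose monomials contains a factor
$\p_x^if\,\p_x^jg$.

The variables
$r=-\frac34(\eta+\Omega D^{-1}\psi_x)$ and $l=-\frac34(\eta-\Omega D^{-1}\psi_x)$
diagonalize the linear part of \eqref{euler}. They satisfy
$$
r_\tau=\p_xF_+(r,l),\qquad l_\tau=\frac{12}\e l_x+\p_xF_-(r,l),
$$
where the coefficient of $\e^j$ in the expansion of $F_\pm$ has weight $2j+4$. Write
$l=\sum_{j=1}^3\e^j\Theta_j(r)+\ell$. To eliminate the terms free of $\ell$ from the equation for
$\ell$, one must equate $12\p_x\Theta_j$ with a known polynomial of weight $2j+3$ that has no
linear part. Every polynomial of weight $5$ or $7$ is a total derivative. In weight $9$, the total
derivatives have codimension one and $r_x^3$ spans a complement. So does $r_x\mathcal R(r)$, where
$\mathcal R(r)=rr_{xx}-r_x^2-r^3$ vanishes on every soliton
$-2\kappa^2\operatorname{sech}^2\kappa x$ (compare \cite{HK}). The $\Theta_j$ can therefore be
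chosen so that
\begin{align}
\ell_\tau&=\frac{12}\e\ell_x+\mathcal A\ell+\mathcal Q(r,\ell)+\mathcal Q(\ell,\ell)
+c\e^2r_x\mathcal R(r)+\e^3\mathcal Q(r,r)+O(\e^5),\label{left}\\
\varphi_\tau&=\sum_{j=0}^3\e^jP_j(r)+F,\qquad
F=\mathcal Q(r,\ell)+\mathcal Q(\ell,\ell)+O(\e^4).\label{right}
\end{align}
Here $\mathcal A$ is a skew-adjoint differential operator with bounded, constant coefficients,
$P_j$ has weight $2j+4$ and $P_0=3r^2-r_{xx}$. The function $\varphi$ is the primitive of $r$
with $\varphi_\tau=F_+$ and initial value $\int_{-\infty}^xr$. The model \eqref{model} also
takes the form \eqref{right}, with $r=-\frac32\zeta$, $\ell=0$ and other $P_1,P_2,P_3$. The two
problems are treated together below.

Let $I_j(u)=\int\frac12(\p_x^ju)^2+\cdots$ be the conserved integrals of the KdV equation and
$X_j=\p_x\nabla I_j$ the commuting fields of its hierarchy, so that $X_1(u)=-u_{xxx}+6uu_x$.
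Forcing terms are measured in the norms
$$
\|f\|_{\mathcal Y^n}=\inf\big\{\|F\|_{H^{n+1}}+\|G\|_{L^1\cap H^n}:\ f=F_x+G\big\}.
$$

\begin{lemma}\label{kodama}
There are constants $c_1=1,c_2,\dots,c_5$ and a substitution $u=r+O(\e)$, polynomial in $\e$,
$\varphi$ and the derivatives of $\varphi$, that transforms \eqref{right} into
\begin{equation}\label{normal}
u_\tau=X(u)+\e^2\mathcal P(u)+f_0,\qquad X=\sum_{j=1}^5c_j\e^{j-1}X_j,\qquad
\mathcal P=\p_xF_3+\e G_2 .
\end{equation}
The differential polynomial $F_3$ has weight $8$ and is at least cubic, while $G_2$ has weight
$11$ and is at least quadratic. As long as $\varphi$ is bounded in $L^\infty$ and $r$ in $H^{n+C}$,
$$
\|u-r\|_{\mathcal Y^n}\lesssim\e,\qquad \|f_0\|_{\mathcal Y^n}\lesssim\e^4+\|F\|_{H^{n+C}} .
$$
The constant $c_5$ is arbitrary.
\end{lemma}

\begin{proof}
Adding $\e^jh$ to the unknown adds $\mathcal Lh$ to the term of order $\e^j$, where
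$\mathcal L=\p_\tau-DX_1(r)$ is evaluated along the KdV flow. One finds
$$
\mathcal Lr_{xx}=12r_xr_{xx},\quad \mathcal Lr^2=6r_xr_{xx}-6r^2r_x,\quad
\mathcal L(\varphi r_x)=3rr_{xxx}+3r_xr_{xx}-3r^2r_x .
$$
Together with $X_2$, these form a basis in weight $7$. Hence there is exactly one combination $h$
of $\varphi r_x$, $r^2$ and $r_{xx}$ that makes the term of order $\e$ a multiple of $X_2$.

The nonlocal part of $h$ is implemented first, by the shear
$\tilde\varphi(x-a\e\varphi(x))=\varphi(x)$ expanded formally in $\e$. Its derivative is
$\tilde r=r+a\e(\varphi r_x+r^2)+\cdots$. The shear multiplies the right-hand side of
\eqref{right} by $1+a\e\tilde r$ and replaces $\p_x$ by $(1+a\e\tilde r)^{-1}\p_x$, so the
equation remains local at all orders.

At order $\e^2$, the linear term determines $c_3$. The symbol of the quadratic term is a symmetric
polynomial of degree five in $\xi_1,\xi_2$. Local quadratic choices of $h$ produce all the
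multiples of $\xi_1\xi_2(\xi_1+\xi_2)$, and $h=\tilde\varphi X_1$ produces
$(\xi_1+\xi_2)(\xi_1^4+\xi_2^4)$. These span, so the quadratic term can be removed. Since
$\int\mathcal Lr^3=-3\int r_x^3$, a multiple of $h=r^3$ makes what is left a total derivative.
The substitution involving $\tilde\varphi X_1$ is made last. Because $X_1$ commutes with $X$, it
creates terms containing an undifferentiated $\tilde\varphi$ only at order $\e^4$. The linear term
of order $\e^3$ determines $c_4$.

Now truncate the substitution after order $\e^3$. Give $\varphi$ weight one and note that each
factor $\varphi$ comes with a factor $\e$. Counting weights shows that every monomial in $u-r$ or
in the remainder is either at least quadratic in $(r,F)$ and their derivatives, or of the form
$\varphi^i\p_x^jr$ or $\varphi^i\p_x^jF$ with $j\ge1$. Both kinds are bounded in $\mathcal Y^n$.
\end{proof}

The first-order step is unique, and both problems reduce to \eqref{ekdv}. Consequently $c_2$ is
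the same for both, and so are the constants $a_i$ in
\begin{equation}\label{common}
u=\mathfrak u+\e(a_1\varphi\mathfrak u_x+a_2\mathfrak u^2+a_3\mathfrak u_{xx})+O(\e^2)+O(\ell),
\qquad \mathfrak u=-\tfrac32\eta\ \text{ or }\ -\tfrac32\zeta .
\end{equation}
Let $\omega(k)=\sum_j4^jc_j\e^{j-1}k^{2j+1}$ and write $\omega'(k)=\nu(k^2)$. The constant $c_5$
is fixed so large that $\nu'(\lambda)\ge6$ and $\nu'(\lambda)\sim1+(\e\lambda)^4$ for
$\lambda\ge0$.

\subsection{Mathematical Theory}
The norm of $L^2(\R)$ is written $\|\cdot\|$, and $\la x\ra=(1+x^2)^{1/2}$. Constants, including
those implicit in $\lesssim$ and $\sim$, never depend on $\e$ or on time.

A real Schwartz function $\eta_0$ is called {\it generic} if $f''+\frac32\eta_0f=0$ has no bounded
solution other than zero. This is the usual condition of scattering theory, and it defines an open
and dense set. It holds for every non-trivial wave of depression, and for
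$A\operatorname{sech}^2x$ unless $\frac32A=j(j+1)$ for an integer $j$.

\begin{theorem}\label{main}
Let $\eta_0$ be generic, $\delta_1>0$, $s\ge0$ and $0<\delta<1$. There are $\e_0,C>0$ such that
the following holds for $0<\e<\e_0$. The solution of \eqref{euler} with initial data
$\eta=\eta_0$, $\psi_x=\mathcal V(\eta_0)$ exists for $0\le t\le\e^{-3+\delta}$. On that interval,
it and the solution $\zeta$ of \eqref{model} with initial value $\eta_0$ satisfy
$\|(\eta,\psi_x,\zeta)\|_{H^s}\le C$ and
\begin{equation}\label{error}
\|\eta(t)-\zeta(t)\|_{H^s}+\|\psi_x(t)-\mathcal V(\zeta(t))\|_{H^s}\le C(\e^2+\e^3t).
\end{equation}
\end{theorem}

From the Boussinesq time $1/\e$ onward, the right-hand side of \eqref{error} is $O(\e^3t)$. This
rate is attained by every generic profile and every member of the family \eqref{model}.

\begin{theorem}\label{sharp}
Under the same hypotheses there are $c,C>0$ such that, for small $\e$,
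$$
\|\eta(t)-\zeta(t)\|\ge c\,\e^3t\qquad\text{for}\quad C\e^{-2}\le t\le\e^{-3+\delta}.
$$
\end{theorem}

\section{The Linearized Flow about a Dispersing Solution}\label{sec3}

In this section $q_\tau=X(q)$ and $0\le\tau\le\e^{-2}$. As $\e\to0$, the initial value of $q$ is
assumed to converge in the Schwartz class to a potential for which $-\p_x^2+q$ has no eigenvalue
and no bounded solution at zero energy. The integrals $I_j$ bound $q$ in every $H^n$.

The following facts from scattering theory are used (see \cite{DT}). Put
$\vartheta=kx+\omega(k)\tau$. The equation $-f''+qf=k^2f$ has Jost solutions
$f_\pm=e^{\pm i\vartheta}m_\pm$, with $m_\pm\to1$ as $x\to\pm\infty$. For real $k$,
\begin{equation}\label{scat}
\T f_\mp=\overline{f_\pm}+R_\pm f_\pm,\qquad |\T|^2+|R_\pm|^2=1,\qquad
m_\pm(-k)=\overline{m_\pm(k)} .
\end{equation}
The coefficients $\T,R_\pm$ do not depend on $\tau$, and the $R_\pm$ are bounded in the Schwartz
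class. The functions $\T$ and $m_\pm$ are holomorphic in the upper half-plane, are smooth up to its
boundary and tend to $1$ at infinity. Moreover $|\T|\sim|k|/\la k\ra$.

Set $\Gamma=\T m_+m_-$, so that $i\Gamma/2k$ is the diagonal Green function. On the real axis,
$2\Re\Gamma=|\T m_+|^2+|\T m_-|^2$. By subharmonicity and the resolvent expansion,
\begin{equation}\label{pos}
|\T m_\pm|^2\le2\Re\Gamma\quad(\Im k\ge0),\qquad
\Gamma(i\kappa)=1-\frac q{2\kappa^2}+o(\kappa^{-2})\quad(\kappa\to\infty),
\end{equation}
uniformly in $x$ and $\tau$. Harnack's inequality then bounds $m_\pm$ on compact subsets of the
open half-plane. For $k=\xi+iy$ with $0<y\le1$, it gives $|m_\pm|\lesssim\la k\ra^Cy^{-2}$.

\subsection{Estimates for the Jost solutions}
Fix a small $\gamma>0$ and put $N=\jt^\gamma$ and $Y=2+\tau+|x|$. The notation $A\lessapprox B$
means $A\le C_\gamma N^CB$. Exponents denoted by $C$ do not depend on $\gamma$. Let $J_0$ be a
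large fixed number.

\begin{lemma}\label{jost}
For every $j\ge0$ and $c>0$,
\begin{equation}\label{decay}
|\p_x^jq|\lessapprox\jt^{-1/2}\big\la x/\jt\big\ra^{-4},\qquad
|\p_x^jq|\lesssim Y^{-4}\quad\text{if }x\ge c\tau .
\end{equation}
Also $|m_\pm|+|\p_xm_\pm|\lesssim Y^C$ for $0<k\le1$.

For each $\tau$, the set $\{(x,k):k>0\}$ is the disjoint union of sets
$\mathcal E_+,\mathcal E_0,\mathcal E_-$ whose sections consist of a bounded number of intervals,
and there are kernels $0\le\Delta\lesssim1$ and $0\le\Delta_1\lesssim\jt^CY^{-J_0}$ with the
following properties.
\begin{itemize}
\item[(a)] On $\mathcal E_\pm$, $m_\pm=a_\pm+O(\Delta)$, where
$\|a_\pm1_{\mathcal E_\pm}\|_{L^\infty_xBV_k}\lessapprox1$. There
$\big||m_\pm|^2-1\big|\lessapprox\Delta$, and $|\p_xm_\pm|\lessapprox\Delta_1$ if $k\le1$.
\item[(b)] $|\Gamma|\lessapprox1$ for all real $x$ and $k$. On $\mathcal E_0$, $1\lessapprox\Delta$
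and $|\p_x\Phi|\lessapprox\Delta_1\|\Phi\|_{L^\infty_x}$ for each quadratic form $\Phi$ in
solutions of $-f''+qf=k^2f$.
\item[(c)] For $0<k_*\le\frac12$, the kernels $\Delta$ and $k^{-1/2}\Delta_11_{\{k_*<k<1\}}$ define
operators from $L^2_k$ to $L^2_x$ with norms $\lessapprox1$ and $\lessapprox|\log k_*|$,
respectively.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: the far field.} This is the set where $x\ge N\tau^{1/3}$ or $x\le-N\tau$. The
Marchenko kernel $\pi^{-1}\int R_\pm e^{\pm2i\vartheta}dk$ and its derivatives are $O(Y^{-J})$
there for every $J$, the sign being that of $x$. On the right this follows by integration by parts,
since $\vartheta'\ge x+6\tau k^2$. On the left it follows because $k$-derivatives of
$R_-e^{-2i\omega\tau}$ of order $j$ are $O(\tau^j)$ in $L^1$. The Marchenko equations are then
solved by Neumann series. They show that $\la k\ra(m_\pm-1)$, $\p_xm_\pm$ and $\p_x^jq$ are
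$O(Y^{-J})$. Assign the two far fields to $\mathcal E_\pm$, with
$\Delta=\Delta_1=Y^{-J_0}\la k\ra^{-1}$. For bounded $\tau$, the classical estimates allow the two
half-lines to be treated in this way. So $N$ may be assumed large.

{\it Step 2: a crude bound.} Extend $R_\pm$ off the real axis so that they decay rapidly and
$|\bar\p R_\pm|\le C_J|y|^J\la k\ra^{-J}$. By \eqref{scat}, the formula
\begin{equation}\label{ext}
m_\pm(-k)=\T m_\mp(k)-R_\pm(k)e^{\pm2i\vartheta(k)}m_\pm(k),\qquad \Im k\ge0,
\end{equation}
extends $m_\pm$ continuously across the axis. Consider a disc of radius $(Y\la k_1\ra)^{-12}$ about a
real point $k_1$. The exponential is bounded there, so $|m_\pm|\lesssim\la k\ra^C|y|^{-2}$ and
$\bar\p m_\pm$ is bounded. Subtract the Cauchy transform of $\bar\p m_\pm$ and apply the sub-mean
inequality to the logarithm of the modulus of the resulting holomorphic function. This yields
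$|m_\pm(k_1)|\lesssim(Y\la k_1\ra)^C$. By Step 1, $\|q\|_{L^1}\lesssim\tau$, so the Volterra
equations bound $m_\pm$ for $|k|\ge\tau$. Hence $|m_\pm|\lesssim Y^C$ in the closed upper
half-plane. The bound for $\p_xm_\pm$ follows from the differential equation.

One elementary observation will turn this crude bound into a good one.
\begin{itemize}
\item[(P)] A holomorphic function bounded by $\tau^C$ on a disc is, on the concentric disc $N$
times smaller, within $\tau^{-1}$ of a polynomial whose degree is bounded in terms of $\gamma$.
\end{itemize}

{\it Step 3: positivity.} Let $-2N\tau\le x\le2N\tau^{1/3}$. Define $k_0\ge0$ by
$\tau\omega'(k_0)=\max(-x,0)$, and set
$$
\mu=k_0+\tau^{-1/3},\qquad \sigma=(\tau\mu)^{-1/2},\qquad \varrho=\mu\sigma .
$$
Then $k_0^2\le N$, $\sigma\le\tau^{-1/3}\le\mu$ and $|\vartheta'(\xi)|\ge6\tau|\xi^2-k_0^2|$. For
$0\le y\le\sigma$, Taylor's formula gives
$\Im\vartheta=y\vartheta'(\xi)+O(\tau y^3\nu'(\xi^2))$. Thus
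$\pm\Im\vartheta\ge\frac12y|\vartheta'(\xi)|-C$, where the sign is that of $\xi^2-k_0^2$.

Multiply the last term in \eqref{ext} by a smooth cut-off in $y/\sigma$ that equals $1$ for
$y\le\sigma/2$ and $0$ for $y\ge\sigma$. On the set
$$
\Sigma_\pm=\{|y|\ge\sigma\}\cup\{\pm(\xi^2-k_0^2)\ge N\varrho/2\}
$$
the extension then satisfies $|m_\pm|\lesssim\tau^C$ and
$|\bar\p m_\pm|\le C_J(\tau\la k\ra)^{-J}$, because $\sigma|\vartheta'(\xi)|\ge3N$ on its second
part. Define $P(k)=m_\pm(k)m_\pm(-k)$ on $\Sigma_\pm$. Both definitions give $P=\Gamma$ for
$y\ge\sigma$. So $P$ is a well-defined even function on $\Sigma_+\cup\Sigma_-$, a set that contains
$\{|k^2-k_0^2|\ge N\varrho\}$.

The Cauchy transform of $\bar\p P$ is even and $O(\tau^{-J}\la k\ra^{-2})$. Subtracting it leaves a
function
$$
P_*=1+\sum_{j\ge1}\alpha_j(k^2-k_0^2)^{-j},\qquad|\alpha_j|\lesssim\tau^C(N\varrho)^j .
$$
On the circle $|k^2-k_0^2|=N^2\varrho$ in the $k^2$-plane, $\Re P_*$ is within $\tau^{-1}$ of a
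trigonometric polynomial $p$ of bounded degree and mean one. By \eqref{pos}, $p\ge-1$ except where
$|y|\le\sigma$. At such points $|\Im k^2|\lesssim N\varrho$, so they fill arcs of angle $O(1/N)$.
Therefore $\|p\|_{L^1}\lesssim1+N^{-1}\|p\|_{L^\infty}$. Since the degree is bounded,
$\|p\|_{L^\infty}\lesssim1$. It follows that $|\alpha_j|\lesssim(N^2\varrho)^j$. In view of
\eqref{pos},
\begin{equation}\label{P}
|P-1|\lesssim\frac{N^2\varrho}{|k^2-k_0^2|}\quad\text{if }|k^2-k_0^2|\ge2N^2\varrho,
\qquad |q|\lesssim N^2\varrho .
\end{equation}
As $\varrho=(\mu/\tau)^{1/2}$, \eqref{decay} follows from this, Step 1 and interpolation with the
Sobolev bounds for $q$.

{\it Step 4: proof of {\rm(a)}.} Outside the far field, let $\mathcal E_\pm$ be defined by
$\pm(k^2-k_0^2)\ge N^3\varrho$, and put
$$
\Delta=\frac\sigma{|k-k_0|+\sigma},\qquad\Delta_1=\mu\Delta .
$$
Since $|k^2-k_0^2|+\varrho\sim(k+\mu)(|k-k_0|+\sigma)$, the function $h=|m_\pm|$ satisfies
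$|h-1|\lessapprox\Delta_1/(k+\mu)$ on $\mathcal E_\pm$ by \eqref{P}, and $h$ is close to $1$. The
same holds on an $x$-interval of length $1/(k+\mu)$, across which $k_0^2$ varies by at most
$\varrho$. The Schr\"odinger equation and the constancy of the Wronskian give
$$
h''=qh+k^2(h^{-3}-h),\qquad \p_xm_\pm/m_\pm=h'/h\pm ik(h^{-2}-1).
$$
Thus $|h''|\lessapprox(k+\mu)\Delta_1$. Interpolation yields $|h'|\lessapprox\Delta_1$, whence
$|\p_xm_\pm|\lessapprox\Delta_1$.

Let $a_\pm$ be $m_\pm$ minus the Cauchy transform of $1_{\Sigma_\pm}\bar\p m_\pm$. The difference is
$O(\tau^{-J}\la k\ra^{-1})$. About a point $k$ of $\mathcal E_\pm$, the function $a_\pm$ is
holomorphic on a disc of radius $|k-k_0|/4$, and it is bounded on the real diameter by \eqref{P}.
By (P), $|\p_ka_\pm|\lesssim N/|k-k_0|$. Furthermore $a_+$ is holomorphic and $O(\tau^C)$ for
$|k|>N$, so $|\p_ka_+|\lesssim\tau^Ck^{-2}$ for large $k$. The total variation is thus
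$O(N\log\tau)$.

{\it Step 5: proof of {\rm(b)}.} On $\mathcal E_\pm$, $|\Gamma|\le2|m_\pm|^2$. On $\mathcal E_0$,
$|k-k_0|\lesssim N^3\sigma$ and $|\vartheta'|\lesssim N^3/\sigma$. By \eqref{P}, $\Gamma$ is bounded
at $k_0+iN^3\sigma$. Harnack's inequality gives $|\Gamma|\lessapprox1$ at the points within
$CN^3\sigma$ of $k_0$ for which $y\ge N^{-10}\sigma$. On the disc of radius $N^{-7}\sigma$ about $k$,
both exponentials $e^{\pm2i\vartheta}$ are bounded. Hence $m_+m_-$ is holomorphic there up to
$O(\tau^{-J})$, while $\T$ may be replaced by a Taylor polynomial. By (P), the bound on the top
part of the smaller disc extends to its center.

Within distance $1/\mu$ of $x$ we have $k^2+|q|\lessapprox\mu^2$. Rescale an interval of length
$N^{-C}/\mu$ to unit length. The quadratic forms in solutions then make up a space that is
$C^1$-close to the quadratic polynomials. This gives the bound for $\p_x\Phi$.

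{\it Step 6: proof of {\rm(c)}.} In the far field the kernels are Hilbert--Schmidt. Elsewhere, with
$g^*$ the Hardy--Littlewood maximal function of $g$,
$$
\int\Delta|g|\,dk\lesssim\sigma\log\tau\,\Big(\inf_{|k-k_0|\le\sigma}g^*(k)+\|g\|\Big).
$$
For $x<0$ one has $\sigma^2|dx|\lesssim dk_0$, while the interval $0<x<N\tau^{1/3}$ has length
$N/\sigma$. The first assertion follows, as does $\int\sigma^2dx\lessapprox1$. Finally,
$k^{-1/2}\Delta_1\lessapprox\Delta$ if $k\ge\mu/2$. If $k\le\mu/2$, then
$k^{-1/2}\Delta_1\lesssim k^{-1/2}\sigma$, which is a Hilbert--Schmidt kernel on $k_*<k<1$.
\end{proof}

\subsection{Subpolynomial growth}
Let $S(\tau,\tau')$ be the solution operator of $V_\tau=DX(q)V$.

\begin{theorem}\label{linear}
For every $\gamma>0$ and $n\ge0$ there is an $n'$ such that
$$
\|S(\tau,\tau')f\|_{H^n}\lesssim\jt^\gamma\|f\|_{\mathcal Y^{n'}},\qquad
0\le\tau'\le\tau\le\e^{-2}.
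$$
\end{theorem}

\begin{proof}
By density, take $f=F_x+G$ with $F,G$ Schwartz functions, and let $V(\tau)=S(\tau,\tau')f$. Write
$\mathbf p=(x,\tau)$ and $\mathbf p'=(x',\tau')$. By \eqref{scat}, the number
$\T f_+(\mathbf p)f_-(\mathbf p')-\T f_-(\mathbf p)f_+(\mathbf p')$ is purely imaginary for real
$k$. Its square is real, so
\begin{equation}\label{swap}
\mathcal K:=\Im\big[\T^2f_+^2(\mathbf p)f_-^2(\mathbf p')\big]
=\Im\big[2\Gamma(\mathbf p)\Gamma(\mathbf p')-\T^2f_-^2(\mathbf p)f_+^2(\mathbf p')\big].
\end{equation}
The two terms containing $\T^2$ have product $\Gamma(\mathbf p)^2\Gamma(\mathbf p')^2$. One of them
is therefore at most $|\Gamma(\mathbf p)\Gamma(\mathbf p')|$ in modulus, and
$|\mathcal K|\lessapprox1$.

For a real test function $h$, Sachs' formula \cite{Sa} reads
\begin{equation}\label{sachs}
\int V(\tau)h\,dx=\frac1\pi\int_0^\infty\frac{dk}k\iint h(x)f(x')\,\p_x\mathcal K\,dx\,dx' .
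\end{equation}
Indeed, $(2ik)^{-1}\T^2\int Vf_-^2dx$ is the variation of $R_+$ and is thus conserved, so it is
enough to consider $\tau=\tau'$. In that case use the first expression in \eqref{swap} for $x'<x$
and the second for $x'>x$, and close the $k$-contour in the upper half-plane. There is no pole, as
$\T(0)=0$. Each of the two large semicircles contributes $\frac12\int fh$.

We first show that, if $G$ is supported in $|x|\le2\jt^5$,
\begin{equation}\label{base}
\|V(\tau)\|_{H^{-1}}\lessapprox\|F\|_{H^1}+\|G\|_{L^1\cap L^2}.
\end{equation}
By the Carleson--Hunt theorem \cite{Hu}, the maximal partial Fourier integral is bounded on $L^2$.
Hence a kernel $e^{\pm2i\vartheta}a(x,k)$ defines an operator on $L^2$ of norm
$\lesssim\|a\|_{L^\infty_xBV_k}$. By Lemma \ref{jost}, the kernels $f_\pm^21_{\mathcal E_\pm}$ and
their conjugates therefore define operators of norm $\lessapprox1$.

Consider $k\ge1$, where $|\T|\sim1$. On $\mathcal E_\pm$, use \eqref{scat} to express $f_\mp^2$
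through $f_\pm^2$, its conjugate and $R_\pm|m_\pm|^2$. On $\mathcal E_0$,
$|f_\pm|^2\lessapprox\Delta$. Since $R_\pm\in L^2$, it follows that
$$
\Big\|\int gf_\pm^2\,dx\Big\|_{L^2(k\ge1)}\lessapprox\|g\|+\sup_I\Big|\int_Ig\,dx\Big|,
$$
the supremum being over intervals. Applied to $g=h_x$ and $g=f$, this disposes of $k\ge1$.

For $k\le1$, move the derivative from $F$ onto $\mathcal K$, and then split the integral according
to the regions containing $(\mathbf p,k)$ and $(\mathbf p',k)$. Use the first expression in
\eqref{swap} if $(\mathbf p,k)\in\mathcal E_+$ or $(\mathbf p',k)\in\mathcal E_-$. Use the second
in the other cases, unless both points lie in $\mathcal E_0$. This writes $\mathcal K$ in terms of
products $\Phi(\mathbf p)\Phi'(\mathbf p')$. Each factor is $\Gamma$, or $\T^2f_\pm^2$, or $f_\pm^2$
restricted to $\mathcal E_\pm$, and at least one factor is of the first two kinds.

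On $\mathcal E_\pm$, such a factor is a quadratic form in $f_\pm,\overline{f_\pm}$ whose coefficients
are bounded functions of $k$. On $\mathcal E_0$, part (b) of the lemma applies. Consequently
$$
|\Phi|\lessapprox1,\qquad \p_x\Phi=k\Phi_1+\Phi_2,\qquad|\Phi_2|\lessapprox\Delta_1,
$$
where the kernel $\Phi_1$ is bounded and has operator norm $\lessapprox1$. If both points lie in
$\mathcal E_0$, then (b) gives directly $|\p_x\mathcal K|\lessapprox\Delta_1(\mathbf p)$ and
$|\p_x\p_{x'}\mathcal K|\lessapprox\Delta_1(\mathbf p)\Delta_1(\mathbf p')$.

Let $k_*=\frac12\jt^{-C_1}$. On $k_*<k<1$, assign $k^{-1/2}$ to each factor and use (c) and the
Cauchy--Schwarz inequality. The factor paired with $G$ is estimated in $L^\infty$. For $k<k_*$, the
only terms in which $1/k$ is not cancelled are $\Phi_2\Phi_2'$ and $\Phi_2\Phi'$. For a factor of the
first two kinds, $\Phi$ and $\Phi_2$ are $O(kY^C)$, because $\T=O(k)$. The same is true of the
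derivatives of $\mathcal K$. Taking the geometric mean with the bound $\Delta_1$, we see that the
integrand in $k$ is $O(k^{-1/2}\jt^C)$ for these terms. The terms containing exactly one of
$\Phi_1,\Phi_1'$ are $O(\jt^C)$ in $L^2_k$. Both contributions are small if $C_1$ is large, and
\eqref{base} is proved.

Next let $f=G$ be supported in $|x|\ge\jt^5$, and let $G^0$ be its evolution under $DX(0)$, an
operator of order eleven. Then
$\|\la x\ra^{-1}G^0\|_{H^{10}}\lesssim\jt\|\la x\ra^{-1}G\|_{H^{20}}$. The difference $V-G^0$ is
driven by $(DX(q)-DX(0))G^0$. By \eqref{decay}, this is the derivative of a function of size
$\jt^{-2}\|G\|_{H^{20}}$ in $H^1$. Duhamel's formula and \eqref{base} now give
$\|V\|_{H^{-1}}\lessapprox\|f\|_{\mathcal Y^{20}}$ for every $f$.

Finally, differentiating the identity $DI_{n'}(q)X(q)=0$ twice gives
$$
\frac d{d\tau}D^2I_{n'}(q)[V,V]=-DI_{n'}(q)D^2X(q)[V,V]=O(\|V\|_{H^{10}}^2).
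$$
Since $D^2I_{n'}(q)[V,V]=\|\p_x^{n'}V\|^2+O(\|V\|^2_{H^{n'-1}})$, interpolation yields
$$
\sup\|V\|_{H^{n'}}\lesssim\|f\|_{H^{n'}}+\jt\sup\|V\|_{H^{-1}}\qquad(n'\ge21),
$$
the suprema being over $[\tau',\tau]$. Interpolate once more, take $n'$ large and decrease $\gamma$.
\end{proof}

\section{Long-time Approximation Theory}\label{sec4}

\subsection{Separation of the solitons}
Let $v$ be bounded in $H^n$ with $n$ large, let $\kappa\sim1$ and suppose
$-\p_x^2+v+\kappa^2\ge c>0$. The Green function of this operator is $O(e^{-c|x-x'|})$, and its
diagonal value $g$ satisfies $g\sim1$. For $x_0\in\R$, define
\begin{equation}\label{back}
\mathcal B(v,\kappa,x_0)=v-2\p_x^2\log\mathfrak h,\qquad
\mathfrak h=\sqrt g\,\cosh\int_{x_0}^x\frac{dx'}{2g}.
\end{equation}
This is the classical B\"acklund transformation (see \cite{DT}). It adds the eigenvalue $-\kappa^2$
below the spectrum, with normalized eigenfunction $\phi$ proportional to $1/\mathfrak h$. Its
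inverse is $v=u-2w_x$, where $w=\phi_x/\phi$.

The following properties can be read from \eqref{back} and the resolvent identity. The map
$\mathcal B$ is smooth and uniformly Lipschitz into $H^n$. The function $\mathcal B-v$ has a bounded
primitive, and $\p_{x_0}\mathcal B$ and its derivatives are $O(e^{-c|x-x_0|})$. Lastly,
\begin{equation}\label{local}
|\p_x^j(D_v\mathcal B\,h)|\lesssim\sum_{i\le j}|\p_x^ih|+e^{-c|\cdot|}*|h| .
\end{equation}

\begin{lemma}\label{coord}
If $u=\mathcal B(v,\kappa,x_0)$ satisfies $u_\tau=X(u)+f$, then
$$
v_\tau=X(v)+\tilde f,\qquad(\kappa^2)_\tau=-\int f\phi^2dx,\qquad
(x_0)_\tau=\mathfrak s(\kappa,v)\big|_{x=x_0}+O(\|f\|).
$$
The map $f\mapsto\tilde f$ is uniformly bounded on $H^j$ and on $\mathcal Y^j$ for $0\le j\le n$.
Here $\mathfrak s+\omega(i\kappa)/(i\kappa)+2v$ is $\e$ times a differential polynomial in $v$
without constant term. The inverse of $\mathcal B$ is uniformly locally Lipschitz in $H^j$.
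\end{lemma}

\begin{proof}
For $f=0$, this is the Darboux covariance of the hierarchy. In the Lax pair, the ratio of two
solutions at energy $-\kappa^2$ is transported with velocity $\mathfrak s$, and $x_0$ is the point
at which the two exponential parts of $\mathfrak h$ are equal.

It remains to linearize the inverse map in the direction $f$. Denote variations by a dot and put
$E=-\kappa^2$. Then $\dot E=\int f\phi^2$, and $u=w_x+w^2+E$ gives
$(\phi^2\dot w)_x=(f-\dot E)\phi^2$. Integrate from $-\infty$ when $x<x_0$ and from $+\infty$ when
$x>x_0$. The kernel $\phi^2(x')/\phi^2(x)$ is then $O(e^{-c|x-x'|})$. As $w+\kappa\tanh(x-x_0)$ is
bounded in $H^n$, it follows that
$$
\big\|\dot w-(2\kappa)^{-1}\dot E\tanh(x-x_0)\big\|_{H^{j+1}}\lesssim\|f\|_{H^j}.
$$
This bounds $\tilde f=f-2\dot w_x$. The bound for $\dot x_0$ follows from
$f=D_v\mathcal B\tilde f+\dot\kappa\p_\kappa\mathcal B+\dot x_0\p_{x_0}\mathcal B$, because
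$\|\p_{x_0}\mathcal B\|\gtrsim1$.
\end{proof}

Let $\bar u_0$ be given by the terms of order $1$ and $\e$ in \eqref{common}, with
$\mathfrak u=-\frac32\eta_0$ and $\varphi=\int_{-\infty}^x\mathfrak u$. In both problems,
$u(0)=\bar u_0+O(\e^2)$ and $\ell(0)=O(\e^3)$ in the Schwartz class. Let $\bar u$ solve
$\bar u_\tau=X(\bar u)$ with initial value $\bar u_0$.

By genericity, the number $d\ge0$ of eigenvalues $-\bar\kappa_1^2<\dots<-\bar\kappa_d^2$ of
$-\p_x^2+\bar u$ is constant for small $\e$, and they stay apart from each other and from zero.
Removing them in turn gives $\bar u=\mathcal B^d(q,\bar\kappa,\bar{\mathbf x})$. Here $\mathcal B^d$
is the $d$-fold composition, $\bar{\mathbf x}=(\bar x_1,\dots,\bar x_d)$, and $q$ is as in Section
\ref{sec3}.

The speeds $s_j=-\omega(i\bar\kappa_j)/(i\bar\kappa_j)=4\bar\kappa_j^2+O(\e)$ are positive and
distinct, and $\bar x_j=s_j\tau+O(1)$. To see the latter, consider the potential from which $j$
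eigenvalues have been removed, at $k=i\bar\kappa_j$. The ratio
$f_+/f_-=e^{-2\bar\kappa_j(x-s_j\tau)}m_+/m_-$ is constant along $x=\bar x_j$. The functions $m_\pm$
are bounded, by \eqref{pos} and the Darboux formula for Jost solutions, and $m_+m_-\sim g\sim1$.

\subsection{The continuation argument}
Put $T=\e^{-2+\delta}$. Choose $\theta\ll\delta$, then $\gamma\ll\theta$, and finally a large
integer $M$. A Sobolev index is called {\it moderate} if it is at most $\theta M/100$. The integer
$M$ is taken so large that the finitely many indices used below, including those required by
Theorem \ref{linear}, are moderate. For functions, $O(A)$ refers to moderate norms. The symbol
$\e^{a-}$ stands for $\e^{a-C\theta}$ with an absolute constant $C$. Thus $T\e^{2-}$ is a positive
power of $\e$, and $\e\lesssim\jt^{-1/2}$ for $\tau\le T$.

Let $U=(\eta,\psi_x)$ or $U=\zeta$. Suppose that on $[0,T_*]\subset[0,T]$ we have
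$u=\mathcal B^d(v,\kappa,\mathbf x)$ and
\begin{equation}\label{boot}
\|U\|_{H^M}+\|\varphi\|_{L^\infty}\le K,\quad\|\ell\|\le\e^2,\quad
\|v-q\|+|\kappa-\bar\kappa|\le\e^{2-\theta},\quad|\mathbf x-\bar{\mathbf x}|\le1 .
\end{equation}
For large $K$, these inequalities are strict at $\tau=0$. Each will be improved when $\e$ is small.
For $f$ bounded in $H^{M/2}$ and moderate $n$, interpolation gives
\begin{equation}\label{interp}
\|f\|_{H^n}\lesssim\e^{-\theta}\|f\|+\e^{20},\qquad\|f\|_{H^n}\lesssim\|f\|^{1-\theta/50}.
\end{equation}

Let $Q_j=-2\bar\kappa_j^2\operatorname{sech}^2\bar\kappa_jx$. The function
$\mathcal B^d(0,\bar\kappa,\mathbf x)$ is the classical $d$-soliton. It equals
$\sum Q_j(x-y_j)+O(e^{-c(\tau+|x|)})$, where $y_j-x_j$ is a constant phase shift. By \eqref{local},
\eqref{boot} and \eqref{interp},
\begin{equation}\label{shape}
u=\sum_jQ_j(x-y_j)+u_R,\qquad u_R=u_R^0+O(\e^{2-}).
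\end{equation}
Here $u_R^0$ is bounded in every Sobolev space and obeys \eqref{decay} for every positive value of
the exponent in $N$. Put $\varsigma=\sum_j\la x-s_j\tau\ra^{-2}$.

\subsubsection{The left-going wave}
Let $\rho=\jt^{-1}\la x/\jt\ra^{-2}+\varsigma$ and $\chi=1+\int_{-\infty}^x\rho$. Then
$1\le\chi\lesssim1$ and $|\chi_\tau|\lesssim\e^{-\theta}\rho+\e^\theta\jt^{-1}$. Invert the
substitution of Lemma \ref{kodama} to first order and use \eqref{shape}. Up to $O(\e^{2-})$, the
derivatives of $r$ are then bounded by $\e^{0-}\min(\rho^{1/2},\jt^{1/2}\rho)$. Since
$\mathcal R(Q_j)=0$, we also have $\|\mathcal R(r)\|\lesssim\e^{0-}\jt^{-1/2}$.

Multiply \eqref{left} by $\chi\ell$ and integrate. The commutator of $\mathcal A$ with $\chi$ has
coefficients $O(\rho)$. Derivatives of $\ell$ are removed by applying \eqref{interp} to $\ell$ and
to $\rho^{1/2}\ell$. The outcome is
\begin{align*}
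\frac d{d\tau}\int\chi\ell^2+\frac{12}\e\int\rho\ell^2\lesssim{}&
\e^{0-}\jt^{1/2}\int\rho\ell^2+\e^{\theta}\jt^{-1}\|\ell\|^2\\
&+\jt^{-1/2}\big(\e^{2-}\|\rho^{1/2}\ell\|+\e^{4-}\|\ell\|\big)+\e^{10}.
\end{align*}
The first term on the right is absorbed, because $\jt^{1/2}\lesssim\e^{-1+\delta/2}$. Hence
\begin{equation}\label{ell}
\sup\|\ell\|^2+\frac1\e\int_0^{T_*}\!\!\int\rho\ell^2\,dx\,d\tau\lesssim\e^{5-}.
\end{equation}
By \eqref{right} and Lemma \ref{kodama}, it follows that $\|f_0\|_{\mathcal Y^n}\lesssim\e^2$ and
\begin{equation}\label{f0}
\int_0^{T_*}\|f_0\|_{\mathcal Y^n}d\tau\lesssim\e^{3-}T^{1/2}+\e^4T\lesssim\e^2 .
\end{equation}

\subsubsection{Correction of the solitons}
The function $\mathcal P(Q_j)$ is odd, and so is the derivative of an even Schwartz function.
Moreover,
$$
DX(Q_j)+s_j\p_x=\p_x\big(-\p_x^2+4\bar\kappa_j^2+6Q_j+O(\e)\big),
$$
where the operator in parentheses preserves parity. The kernel of its leading part is spanned by
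the odd function $Q_j'$. Two steps of an expansion in $\e$ therefore produce an even Schwartz function
$W_j$ with $(DX(Q_j)+s_j\p_x)W_j=-\mathcal P(Q_j)+O(\e^2)$.

Set $\hat u=u-\e^2\sum W_j(x-y_j)$. Lemma \ref{coord} and \eqref{decay} give
$(y_j)_\tau=s_j+O(\jt^{-2}+\e^{2-})$. Products of $Q_j(x-y_j)$ or $W_j(x-y_j)$ with the other terms of
\eqref{shape} are also $O(\jt^{-2}+\e^{2-})$. Therefore
\begin{equation}\label{hat}
\hat u_\tau=X(\hat u)+\hat f,\qquad\hat f=\e^2\mathcal P(u_R)+f_1,\qquad
\int_0^{T_*}\|f_1\|_{\mathcal Y^n}d\tau\lesssim\e^2 .
\end{equation}
The polynomial $F_3$ is at least cubic. The quadratic part of $G_2$ contains an odd number of
derivatives and is thus a total derivative. Put $u_R$ in $L^2$ once in these terms and twice in the
rest of $G_2$, and use \eqref{decay} for the other factors. This gives
$\|\mathcal P(u_R)\|_{\mathcal Y^n}\lesssim\jt^{-1+\gamma}$.

\subsubsection{The radiation}
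The coordinates $(\hat v,\hat\kappa,\hat{\mathbf x})$ of $\hat u$ are within $O(\e^2)$ of those of
$u$. By Lemma \ref{coord}, the difference $V=\hat v-q$ is initially $O(\e^2)$ in $\mathcal Y^n$ and
satisfies
$$
V_\tau=DX(q)V+\p_x\mathcal Q(V,V)+\tilde f,\qquad
\|\tilde f\|_{\mathcal Y^n}\lesssim\|\hat f\|_{\mathcal Y^n}.
$$
Since $V=O(\e^{2-})$, Theorem \ref{linear} yields
\begin{equation}\label{rad}
\|V\|_{H^{s+30}}\lesssim\jt^\gamma\big(\e^2\jt^\gamma+\tau\e^{4-}\big)\lesssim\e^2\jt^{2\gamma}.
\end{equation}

Near the solitons there is no loss on average. Let $\chi_j=1+\tanh c(x-s_j\tau)$ with $c$ small. The
third-order part of the equation contributes $-\int\chi_j'(3V_x^2+s_jV^2)+\int\chi_j'''V^2$ to the
time derivative of $\int\chi_jV^2$. The other linear terms contribute
$O((\e+\jt^{-2})\|V\|_{H^{11}}^2)$, by \eqref{decay}. With
$V_{\rm loc}^2=\sum_j\int\chi_j'(V^2+V_x^2)$, it follows that
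\begin{equation}\label{kato}
\int_0^\tau V_{\rm loc}^2\,d\tau'\lesssim\e^4\jt^{4\gamma}(1+\e\tau)\lesssim\e^4\jt .
\end{equation}

\subsubsection{Speeds and positions}
For large $\tau$, the potential $\hat u$ is small away from the points $s_i\tau$. The first $d$
eigenfunctions $\phi_j$ are thus $O(\sum_ie^{-c|x-s_i\tau|})$, and
$\int|\mathcal P(u_R)|\phi_j^2\lesssim\jt^{-2}+\e^{2-}$. As
$(\hat\kappa_j^2)_\tau=-\int\hat f\phi_j^2$, \eqref{hat} gives $|\hat\kappa-\bar\kappa|\lesssim\e^2$.

Now subtract the equations for $\hat x_j$ and $\bar x_j$ given by Lemma \ref{coord}. The potential
that appears in $\mathfrak s$ contains only the radiation and the slower solitons. By \eqref{local}
and \eqref{decay},
$$
|(\hat{\mathbf x}-\bar{\mathbf x})_\tau|\lesssim
\e^2+\jt^{-2}|\hat{\mathbf x}-\bar{\mathbf x}|+V_{\rm loc}+\e\|V\|_{H^{20}}+\|\hat f\| .
$$
Gronwall's lemma and \eqref{kato} give $|\hat{\mathbf x}-\bar{\mathbf x}|\lesssim\e^2\jt$. The last
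three inequalities in \eqref{boot} have now been improved, and
\begin{equation}\label{compare}
\|u-\bar u\|_{H^{s+20}}\lesssim\e^2\jt .
\end{equation}

\subsubsection{The primitive}
Test $-\p_x^2+q\ge0$ on a function that equals $1$ on an interval $I$ and falls to zero over a unit
distance. This gives $\int_Iq\ge-C$ for all intervals, and so for half-lines. Since $\int_\R q$ is
conserved, $|\int_Iq|\le C$. By \eqref{back} and Lemma \ref{kodama},
$$
\Big|\int_Ir\,dx\Big|\le C_0+|I|^{1/2}\e^{2-\theta}
$$
for small $\e$, with $C_0$ independent of $K$. On the other hand, \eqref{right} gives
$\|\varphi(\tau)-\varphi(0)\|\lesssim T$. Every interval of length $\e^{-4+\delta}$ therefore contains
a point where $|\varphi(\tau)-\varphi(0)|\le1$. Hence $\|\varphi\|_{L^\infty}$ has a bound
independent of $K$.

\subsubsection{Conclusion}
Let $S_\lambda$ be a smooth Fourier cut-off, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for
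$|\xi|\ge2\lambda$. The remaining ingredient is proved in the next section.

\begin{proposition}\label{high}
Assume \eqref{boot} and let $\gamma'>0$. If $\e$ is small, then
$\|(1-S_\lambda)U\|\lesssim\lambda^{-3M/2}$ on $[0,T_*]$ for all $\lambda\ge\e^{-\gamma'}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Each component of $U$ is within $C\e$, in $L^2$, of $-\frac23\mathcal B^d(q,\bar\kappa,\mathbf x)$.
The Sobolev norms of this function do not depend on $K$. Proposition \ref{high} with
$\gamma'=1/(2M)$ thus bounds $\|U\|_{H^{M+5}}$ independently of $K$. All of \eqref{boot} has been
improved. By (G4) and the global theory of \cite{BCPS}, we may take $T_*=T$.

Distinguish the two problems by the superscripts $\rm w$ (water waves) and $\rm m$ (model). The
solutions $\bar u^{\rm w}$ and $\bar u^{\rm m}$ have the same initial value. The fields $X^{\rm w}$
and $X^{\rm m}$ commute and differ by $O(\e^2)$, and every flow of the hierarchy preserves the $I_j$.
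Hence $\bar u^{\rm w}-\bar u^{\rm m}=O(\e^2\tau)$. By \eqref{compare},
$\|u^{\rm w}-u^{\rm m}\|_{H^{s+20}}\lesssim\e^2\jt$.

It follows from \eqref{common} that $\|\eta-\zeta\|_{H^{s+20}}\lesssim\e+\e^2\jt$, which is the
required bound when $\tau\ge1/\e$. When $\tau\le1/\e$, this estimate and \eqref{right} give
$\|\varphi^{\rm w}-\varphi^{\rm m}\|_{L^\infty}\lesssim\e\jt$. Inserting both in \eqref{common} gives
$\|\eta-\zeta\|_{H^{s+10}}\lesssim\e^2\jt$. Finally, $\psi_x-\mathcal V(\eta)=O(\e^{5/2-})$ by
\eqref{ell}.
\end{proof}

\section{High-frequency Estimates}\label{sec5}

Short waves pass quickly through the long wave, and for that reason they gain little energy from it.
This section makes the observation quantitative. Assume \eqref{boot}, and define
$$
e(\lambda)=\sup_{[0,T_*]}\|(1-S_\lambda)(\eta,\psi)\|\quad\text{or}\quad
e(\lambda)=\sup_{[0,T_*]}\|(1-S_\lambda)\zeta\| .
$$
By \eqref{shape}, $u$ is within $O(\e^{2-})$ of a function bounded in every Sobolev space. Since
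$\varphi_x=u+O(\e)$, the primitive $\varphi$ is within $O(\e)$ of a function all of whose derivatives
are bounded. Inverting \eqref{common} and using \eqref{ell}, we obtain
\begin{equation}\label{start}
e(\e^{-\gamma'})\lesssim\e^{2-}\qquad\text{for every }\gamma'>0 .
\end{equation}

\subsection{A linear estimate}
Fix a small $\gamma'$ and let $\lambda\ge\e^{-\gamma'}$. A quantity is {\it negligible} if it is
$O(\lambda^{-J})$ for every $J$. Write $f\prec h$ if $f$ and its derivatives up to a large fixed order
are bounded pointwise by $Ch$. For a symbol, each $\xi$-derivative is also required to gain a factor
$1/\xi$. Put
$$
\beta=\jt^{-1/2+\gamma'/10},\qquad\mathfrak e=\varsigma+\e\beta^2+\e^{2-},\qquad\D=\p_\tau+b\p_x,
$$
where $b$ is a real Lipschitz function. Suppose there are real functions $\chi$ and $\bar r$ with
\begin{equation}\label{bg}
\begin{gathered}
1\le\chi\lesssim1,\qquad\chi_x\sim\varsigma,\qquad\chi_x\prec\varsigma,\qquad\D\chi\prec\varsigma,\\
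\bar r\prec\beta+\varsigma,\qquad(\D+i\omega_0(D))\bar r\prec\beta^2+\varsigma .
\end{gathered}
\end{equation}
Here $\omega_0=-\xi^3+c\e\xi^5$, and the spectrum of $\bar r$ lies in
$|\xi|\lesssim\Lambda:=\min(\lambda^{1.1},\e^{-1/4})$.

For a symbol $B(\xi',\xi)$, let $B[f]$ be the pseudodifferential operator with symbol
$B(D_x,\xi)f(x)$. An operator is called {\it admissible} if it is the sum of $B[\bar r_x]$ and an
operator with symbol $\prec\mathfrak e$, where
$|\p_{\xi'}^i\p_\xi^jB|\lesssim\la\xi'\ra^C\xi^{-j}$. The term applies in particular to functions,
viewed as multiplication operators. Consider the system
\begin{equation}\label{sys}
\D Z_j+i\omega_j(D)Z_j+i\sum_\iota a_\iota p_{j\iota}(D)Z_j=\sum_k\mathcal L_{jk}Z_k+g_j
\end{equation}
at frequencies $\xi\ge\lambda^{1.2}$. The $p_{j\iota}$ are real symbols of order one and the
$a_\iota\prec\beta+\varsigma$ are real functions. The operators $\mathcal L_{jk}$ and the functions
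$b_x$, $\p_xa_\iota$ are admissible. All coefficients have spectrum in $|\xi|\lesssim\lambda^{1.1}$.
Two cases are allowed.
\begin{itemize}
\item[(W)] $j=\pm$, $\omega_\pm=6\e^{-1}(\pm\Omega(\xi)-\xi)$, and there is a single $a$, with
$p_\pm=\pm6\Omega$.
\item[(M)] There is one component, its $\omega_j=-\xi^3(1+O(\e\xi^2))$ is the symbol arising from
\eqref{model}, and $\lambda\le\e^{-1/8}$.
\end{itemize}
Let $\varpi(\xi)=\la\lambda^{1.4}/\xi\ra^{-L}$, cut off smoothly to $\xi\ge\lambda^{1.2}$. In case
(M), multiply it by $\la\e^{1/4}\xi\ra^{-L}$ and cut it off also to $\xi\le\e^{-1/3}$.

\begin{lemma}\label{short}
Let $Z$ solve \eqref{sys} and be bounded in $H^1$. Given $J$, if $L$ is large and $\e$ is small, then
$$
\sup\|\varpi(D)Z\|\lesssim\|\varpi(D)Z(0)\|+\int_0^{T_*}\|\varpi(D)g\|\,d\tau+\lambda^{-J}.
$$
\end{lemma}

\begin{proof}
Put $z=\varpi(D)Z$. Away from the cut-offs, $\varpi(\xi+\xi')/\varpi(\xi)-1$ is $\xi'/\xi$ times a
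symbol of order zero when $|\xi'|\lesssim\lambda^{1.1}$. Near them, $\varpi$ is an arbitrarily high
negative power of $\lambda$. Thus, up to errors covered by $\lambda^{-J}$, $z$ solves a system of the
form \eqref{sys} with source $\varpi(D)g$.

On the support of $\varpi$, the speeds $\mathfrak g_j=-\omega_j'$ are positive elliptic symbols. One
has $\mathfrak g_-\sim\e^{-1}$, while $\mathfrak g_j\sim\min(\xi^2,\e^{-1})$ for the other
components. Their minimum $\mathfrak g_*\sim\min(\lambda^{2.4},\e^{-1})$ is much larger than
$\Lambda^2$. We use the symbolic calculus with temperate weights. In particular, an operator with
symbol $\prec\varsigma$ has quadratic form $O(\int\varsigma|z|^2)$.

Differentiate $\la\chi z,z\ra$, the bracket denoting the $L^2$ inner product. The commutator
$i[\omega_j(D),\chi]$ equals $-\mathfrak g_j^{1/2}\chi_x\mathfrak g_j^{1/2}$ up to a symbol
$\prec\varsigma\mathfrak g_j/\xi$. Its form is therefore at most
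$-c\mathfrak g_*\int\varsigma|z|^2$. The first-order terms give commutators with $\chi b$ and
$\chi a_\iota$, in which $b$ appears undifferentiated only through $\D\chi$. Hence
\begin{equation}\label{en}
\frac d{d\tau}\la\chi z,z\ra+c\mathfrak g_*\int\varsigma|z|^2\le\Re\la\chi B[\bar r_x]z,z\ra
+C\int\mathfrak e|z|^2+C\|\varpi(D)g\|\,\|z\|
\end{equation}
for a matrix of symbols $B$. To remove the first term on the right, set
$$
\mathcal C_{jk}(\xi',\xi)=\frac{\xi'B_{jk}(\xi',\xi)}{\omega_k(\xi)+\omega_0(\xi')-\omega_j(\xi+\xi')},
\qquad |\xi'|\lesssim\Lambda .
$$
For $j=k$ the denominator is comparable to $\xi'\mathfrak g_j$, since $\Lambda^2\ll\mathfrak g_*$.
For $j\ne k$ it is comparable to $\Omega(\xi)/\e$. The entries of $\mathcal C[\bar r]$ thus have
symbols $\prec(\beta+\varsigma)/\mathfrak g_j$ on the diagonal and $\prec(\beta+\varsigma)\e/\Omega$
off it. In particular,
$$
\mathcal H=\la\chi z,z\ra+\Re\la\chi\,\mathcal C[\bar r]z,z\ra\sim\|z\|^2 .
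$$

In the derivative of the correction, the terms involving $\omega_j$, $\omega_k$ and $\omega_0$ cancel
$\la\chi B[\bar r_x]z,z\ra$. The remaining terms are of three kinds.
\begin{itemize}
\item Those in which $\chi$ is differentiated have symbols $\prec\varsigma$. This includes
$[\omega_j(D),\chi]\mathcal C_{jk}[\bar r]$, because $\mathcal C_{jk}$ gains $1/\mathfrak g_j$.
\item The term $\mathcal C[(\D+i\omega_0(D))\bar r]$ and the products of $\mathcal C[\bar r]$ with
$b_x$ or $\mathcal L$ have symbols $\prec\varsigma+\beta^2/\mathfrak g_*$.
\item So do the terms coming from $a_\iota p_{j\iota}$. On the diagonal they are commutators. Off the
diagonal, the factor $\e/\Omega$ compensates for $p_\pm$.
\end{itemize}
All multiples of $\int\varsigma|z|^2$ are absorbed by the left-hand side of \eqref{en}. Therefore
$$
\mathcal H_\tau\lesssim(\beta^2/\mathfrak g_*+\e^{2-})\mathcal H+\|\varpi(D)g\|\mathcal H^{1/2}.
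$$
The integral of the coefficient of $\mathcal H$ over $[0,T]$ tends to zero with $\e$, and the lemma
follows.
\end{proof}

\subsection{The water-wave equations}
Write $\eta=\underline\eta+\eta^\sharp$ and $\psi=\underline\psi+\psi^\sharp$, where
$(\underline\eta,\underline\psi)=S_\lambda(\eta,\psi)$. Evaluate $\mathcal G$, $\mathsf v$ and
$\mathsf w$ at $(\underline\eta,\underline\psi)$, and put
$$
\phi=\psi^\sharp-\e\mathsf w\eta^\sharp,\qquad
\mathfrak a=1+\e\big(\p_t+(\e\mathsf v-1)\p_x\big)\mathsf w .
$$
Taylor's formula, (G1) and (G2) give, in the moving frame,
\begin{equation}\label{linww}
\eta^\sharp_t+\big((\e\mathsf v-1)\eta^\sharp\big)_x-\e^{-1}\mathcal G\phi=E_1,\qquad
\phi_t+(\e\mathsf v-1)\phi_x+\mathfrak a\eta^\sharp=E_2 .
\end{equation}
Each $E_i$ is the sum of a quadratic remainder, which is $O(\e\,e(\lambda)^{2-\theta})$ by
\eqref{interp}, and a residual depending only on $(\underline\eta,\underline\psi)$ and its time
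derivative.

The residuals and the coefficients are analytic, translation-invariant functions of quantities with
spectrum in $[-2\lambda,2\lambda]$. The term of degree $j$ in such a function has spectrum in
$[-2j\lambda,2j\lambda]$ and size $O((C\e)^{j-1})$. Its derivatives of order $n$ are therefore
$O(\lambda^n)$ for every $n$. This property survives products and the change of variable made next.
Frequencies above $\lambda^{1.1}$ in these functions are consequently negligible and will be discarded.

Define
$$
\jmath=-D\Omega^{-1}\mathcal M(\e\underline\eta)^{-1}D\Omega^{-1}\underline\eta
=-\underline\eta+\e\big(\underline\eta^2+\tfrac13\underline\eta_{xx}\big)+O(\e^2),\qquad
\alpha=x+\e\int_0^x\jmath\,dx' .
$$
Since $\mathcal Gx=-\e^2\underline\eta_x$, we have $\mathcal G\alpha=0$. The harmonic extension of
$\alpha$ thus has zero normal derivative on both boundaries. In unscaled variables it is the real part
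of a conformal map of the fluid onto the undisturbed strip. Therefore
$\e^{-1}\mathcal G=\alpha_x\Omega(D_\alpha)^2$.

Take $\alpha$ as the space variable, and put
$$
\mathsf n=\eta^\sharp/\alpha_x,\qquad(1+\e a)^2=\mathfrak a\alpha_x,\qquad
b=\alpha_\tau+6(\mathsf v-\jmath+\e\mathsf v\jmath),\qquad
Z_\pm=(1+\e a)\mathsf n\pm i\Omega\phi .
$$
Then \eqref{linww} becomes
\begin{align*}
\D Z_\pm+i\omega_\pm(D)Z_\pm\pm6ia\Omega Z_\pm={}&\big(\e\D a-6a_\alpha-(1+\e a)b_\alpha\big)\mathsf n\\
&\mp i[\Omega,b]\phi_\alpha\mp6i[\Omega,a](1+\e a)\mathsf n+g_\pm,
\end{align*}
where $\|\varpi(D)g\|\lesssim e(\lambda)^{2-\theta}+\lambda^{-J}$.

We check the hypotheses of Lemma \ref{short}. In the original variable,
$\D=\p_\tau+6(\mathsf v-\jmath+\e\mathsf v\jmath)\alpha_x^{-1}\p_x$. So
$\chi=1+\int_{-\infty}^x\varsigma$ satisfies \eqref{bg}. By \eqref{right}, \eqref{shape} and
\eqref{ell}, so does $S_{\min(\lambda,\e^{-1/5})}r$. As a function of $\alpha$, its part above
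frequency $\Lambda/10$ is $O(\e^{20})$, by the preceding discussion if $\Lambda=\lambda^{1.1}$ and by
the $H^M$ bound otherwise. The same holds for $b_\alpha$ and for $\D$ applied to this function.
Truncating it at frequency $\Lambda$ gives a suitable $\bar r=r+O(\e^{2-})$.

By (G3), \eqref{ell} and \eqref{start}, each of $\mathsf v$, $\jmath$ and $a$ has the form
$$
p(\p_x)r+\e\mathcal Q(r,r)+O(\e^{2-})
$$
for a polynomial $p$. The remainder has the same size after application of $\e\p_\tau=6\p_t$. Since
$\alpha_{\tau x}=\e\jmath_\tau$ and $\e r_\tau=-\e r_{xxx}+\e\mathcal Q(r,r)+O(\e^2)$, the functions
$b_\alpha$, $a_\alpha$ and $\e\D a$ are admissible. The right-hand side above is therefore an
admissible operator applied to $Z$, plus $g$.

The high frequencies of the initial data are negligible. The lemma bounds the part of
$(\mathsf n,\phi)$ above frequency $C\lambda^{1.4}$ in $\alpha$. The rest is negligible above frequency
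$\lambda^{3/2}$ in $x$. We conclude that, for every $J$,
\begin{equation}\label{rec}
e(\lambda^{3/2})\lesssim Te(\lambda)^{2-\theta}+\lambda^{-J},\qquad\lambda\ge\e^{-\gamma'}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{high} for \eqref{euler}]
By \eqref{start}, the inequality $e(\lambda)\le T^{-1-2\theta}\lambda^{-A}$ holds with $A=1$ at
$\lambda=\e^{-\gamma'}$, provided $\gamma'<\delta/2$. If it holds at $\lambda$ with exponent $A$,
then \eqref{rec} gives it at $\lambda^{3/2}$ with exponent $\min(1.3A,3M)$. The exponent $3M$ is
reached after a number of steps independent of $\gamma'$, and it persists thereafter. Since $\gamma'$
is arbitrary, $e(\lambda)\lesssim\lambda^{-2M}$ for all $\lambda\ge\e^{-\gamma'}$.
\end{proof}

\subsection{The model equation}
Unlike \eqref{euler}, equation \eqref{model} has short waves, at $\xi\sim\e^{-1/2}$, whose group
velocity equals the long-wave speed. They are controlled by means of the Hamiltonian structure. With
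$\mathcal J=1+\frac\e{12}D^2+\delta_1\e^2D^4$, the equation reads
\begin{equation}\label{mov}
\mathcal J\zeta_\tau=-6\p_x\Big\{\frac16\zeta_{xx}+\frac7{180}\e\zeta_{xxxx}+\frac34\zeta^2
+\frac7{48}\e(2\zeta\zeta_{xx}+\zeta_x^2)-\frac\e8\zeta^3\Big\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{high} for \eqref{model}]
Let $\lambda=\e^{-\gamma'}\le\e^{-1/8}$, $\underline\zeta=S_\lambda\zeta$ and
$\zeta^\sharp=\zeta-\underline\zeta$. The nonlinear terms in braces have as their linearization at
$\underline\zeta$ the symmetric operator
$$
\mathcal W=\frac32\underline\zeta-\frac38\e\underline\zeta^2
+\frac7{24}\e\big(\underline\zeta_{xx}+\p_x\underline\zeta\,\p_x\big),
$$
where the last term sends $f$ to $(\underline\zeta f_x)_x$. Lemma \ref{short} applies in case (M),
with $b=0$ and $\bar r=S_\lambda r$. It gives
$\|\varpi(D)\zeta^\sharp\|\lesssim Te(\lambda)^{2-\theta}+\lambda^{-J}$, whence
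\begin{equation}\label{rec1}
e(\lambda^{3/2})\lesssim Te(\lambda)^{2-\theta}+\lambda^{-J}+e(\e^{-1/4}).
\end{equation}

Let $\Pi$ be a smooth, non-negative Fourier cut-off to $\xi\ge\lambda^{1.8}$. Up to a quantity
$O(e(\lambda)^{3-\theta})$, the time derivative of the wave action
$\la\Pi\mathcal JD^{-1}\zeta^\sharp,\zeta^\sharp\ra$ is a constant multiple of
$\la i[\Pi,\mathcal W]\zeta^\sharp,\zeta^\sharp\ra$. This commutator is bounded and involves only
frequencies comparable to $\lambda^{1.8}$, where $\varpi\sim1$. The action is therefore
$O(T^3e(\lambda)^{3-\theta}+\lambda^{-J})$. It controls a norm of order $-\frac12$, and interpolation
with the $H^M$ bound gives
\begin{equation}\label{rec2}
e(\e^{-1/4})\lesssim\min\big(\e^{M/4},\,T^2e(\lambda)^{4/3}+\lambda^{-J}\big).
\end{equation}

Suppose $e(\e^{-\gamma'})\lesssim\e^A$ for all $\gamma'>0$. By \eqref{rec1} and \eqref{rec2}, the same
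holds with $A$ replaced by
$$
\min\big\{(2-\theta)A-2+\delta,\ \max(M/4,\tfrac43A-4)\big\}.
$$
Starting from \eqref{start}, these exponents tend to infinity. Finally, $\p_x\mathcal J^{-1}$ maps
$H^{n-2}$ to $H^{n+1}$ with norm $O(\e^{-2})$. Duhamel's formula for \eqref{mov} and induction on $n$
show that each norm $\|\zeta\|_{H^n}$ is bounded on $[0,T_*]$ by a power of $1/\e$. By interpolation,
$(1-S_\lambda)\zeta$ is bounded in $H^{2M}$ for $\lambda=\e^{-\gamma'}$.
\end{proof}

\section{The Dispersion Relation and the Size of the Error}\label{sec6}

In terms of the unscaled wavenumber $k$, the phase speeds of \eqref{euler} and \eqref{model} both
begin with $1-\frac16k^2+\frac{19}{360}k^4$. The coefficients of $k^6$ are $-\frac{55}{3024}$ and
$\frac16\delta_1-\frac{19}{4320}$, respectively. As observed in \cite[Section 5]{BCPS}, they agree
only for the inadmissible value $\delta_1=-\frac{139}{1680}$. The substitution of Lemma \ref{kodama}
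does not alter the linear part of the equation, so $c_3^{\rm w}\ne c_3^{\rm m}$.

\begin{proof}[Proof of Theorem \ref{sharp}]
The functions $q^{\rm w}$ and $q^{\rm m}$ have the same initial value. Since the flows commute,
$$
q^{\rm w}-q^{\rm m}=\e^2\tau(c_3^{\rm w}-c_3^{\rm m})X_3(q^{\rm m})+O(\e^3\tau+\e^4\tau^2).
$$
By \eqref{decay}, as $\tau\to\infty$,
$$
\|X_3(q^{\rm m})\|=\|\p_x^7q^{\rm m}\|+o(1),\qquad
\tfrac12\|q^{\rm m}_x\|^2=I_1(q^{\rm m})+o(1).
$$
In the absence of eigenvalues, the trace formula of \cite{ZF} expresses $I_1$ as a positive multiple
of $\int k^4\log|\T|^{-1}dk$. This is bounded below, because $|\T|\le1$ and $\T=O(k)$. By
interpolation, $\|\p_x^7q^{\rm m}\|$ is bounded below as well. Thus
$\|q^{\rm w}-q^{\rm m}\|\gtrsim\e^2\tau$ for $1/\e\le\tau\le T$.

By \eqref{rad} and Lemma \ref{coord},
$\|u^{\rm w}-u^{\rm m}\|\gtrsim\|v^{\rm w}-v^{\rm m}\|\gtrsim\e^2\tau$. According to \eqref{common},
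$u^{\rm w}-u^{\rm m}=-\frac32(\eta-\zeta)+O(\e)$. The assertion follows when $\e\tau$ is large enough.
\end{proof}

\section{Concluding Remarks}\label{sec7}

For generic localized waves, the Hamiltonian model \eqref{model} has exactly the accuracy that its
derivation suggests, and it keeps that accuracy almost until the time $\e^{-3}$. The proof also
describes the water wave itself on this interval. By \eqref{shape} and \eqref{ell}, it consists of
finitely many solitary waves, a dispersing tail of height $O(\la\e t\ra^{-1/2+\gamma})$ and a
left-going part whose norm is at most about $\e^{5/2}$.

Several cases are not covered. The endpoint $\delta=0$ is not reached. Profiles with a zero-energy
resonance, which include the exact multi-soliton profiles of the KdV equation, are excluded, because a
perturbation of order $\e$ may create an additional small eigenvalue. The Hamiltonian structure of
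\eqref{model} was used to obtain \eqref{rec2}, so nothing is asserted about the other equations in
\cite{BCPS}. Finally, the argument rests on dispersion and does not apply to periodic waves.

\end{document}
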